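\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Op}{\mathrm{Op}}

\title{Exponentially small tunnelling across KAM tori and concentration of eigenfunctions on Grauert tube boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,g)$ be a closed real-analytic surface. We prove two exponential estimates at large frequency $\lambda$, assuming neither symmetry nor integrability.

\noindent
1): If two Gaussian wave packets are separated by a family of KAM tori of positive measure, the transition amplitude between them under the wave group is $O(e^{-c\lambda})$, for all times up to $\lambda^{2-\epsilon}$.

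\noindent
2): Suppose that $\gamma$ is an elliptic closed geodesic of twist type. For almost every metric in a conformal one-parameter family through $g$, a positive proportion of the Laplace eigenfunctions are $O(e^{-c\lambda})$ outside any given neighbourhood of $\gamma$.

As an application, the Husimi distributions of these eigenfunctions concentrate exponentially on Grauert tube boundaries, and their complex zeros do not equidistribute.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed connected real-analytic Riemannian surface, $S=S^*M$ its unit cosphere bundle, and $\Delta\ge0$ its Laplacian. Let $(\varphi_j)_{j\ge1}$ be an orthonormal basis of eigenfunctions, with $\Delta\varphi_j=\lambda_j^2\varphi_j$ and $0=\lambda_1\le\lambda_2\le\cdots$.

The metric determines a plurisubharmonic function $\sqrt\rho$ on a complexification of $M$, hence Grauert tubes $\tilde M^\tau=\{\sqrt\rho<\tau\}$ with boundaries $X^\tau\cong S$. Each unit speed geodesic extends to a holomorphic map of a strip, along which $\sqrt\rho$ is the absolute value of the imaginary part. By Boutet de Monvel's theorem \cite{bdm,leb}, all the $\varphi_j$ have holomorphic extensions $\tilde\varphi_j$ to one tube $\tilde M^{\tau_1}$, and locally uniformly
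\begin{equation}\label{eq:bdm}
\lambda_j^{-1}\log|\tilde\varphi_j|\le\sqrt\rho+o(1).
\end{equation}
Up to powers of $\lambda_j$, the restriction of $e^{-2\tau\lambda_j}|\tilde\varphi_j|^2$ to $X^\tau$ is the Husimi distribution of $\varphi_j$, which locates $\varphi_j$ in phase space.

Chang and Rabinowitz \cite{cr} found the scaling asymptotics of smoothed spectral kernels on $X^\tau$. Gallivanone and Paoletti \cite{gp} showed that a group of isometries confines the kernel of each isotypical component to the zero locus of the moment map, up to $O(\lambda^{-\infty})$. The zeros of $\tilde\varphi_j$, however, respond only to concentration of \emph{exponential} strength, that is, to a strict inequality in (\ref{eq:bdm}). If the geodesic flow is ergodic, Zelditch \cite{z07} proved that along a subsequence of density one
\begin{equation}\label{eq:zeros}
\lambda_j^{-1}\,[\tilde\varphi_j=0]\longrightarrow\frac{i}{\pi}\,\partial\bar\partial\sqrt\rho .
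\end{equation}
On negatively curved surfaces, exponential concentration is excluded for all eigenfunctions by \cite{djn}. It does occur on surfaces of revolution, where variables separate. We ask whether it survives when symmetry and integrability are lost.

What survives classically is a Cantor family of invariant tori, which orbits cannot cross. Waves do cross them, by \emph{dynamical tunnelling} \cite{dh}. The gaps between the tori are dense and contain resonances, which are known in physics to enhance the crossing \cite{bsu}. Quasimodes with error $O(\lambda^{-\infty})$ were constructed near elliptic geodesics and KAM tori in \cite{ral,cdv,laz}. For analytic Hamiltonians, Popov \cite{pop} improved the error to $\exp(-c\lambda^{a})$ with $a<1$; the loss in the exponent reflects the Gevrey regularity of the normal form. Gomes and Hassell \cite{gh} proved that, for almost every member of suitable families, true eigenfunctions place positive mass on KAM tori. None of these estimates is visible at the scale of (\ref{eq:bdm}).

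The aim of this paper is to reach the exponent $a=1$. To our knowledge this has not been done before for tunnelling across KAM tori.

\subsection{Tunnelling estimates}

\begin{defn}\label{def:barrier}
Let $\Sigma\subset S$ be a compact real-analytic surface, possibly disconnected, such that $S\setminus\Sigma$ is the disjoint union of two open sets $S_-$, $S_+$, each with boundary $\Sigma$. We call $\Sigma$ a \emph{KAM barrier} if there are a compact set $\mathcal C\subset[0,1]$, with $|\mathcal C\cap[0,a]|>0$ for all $a>0$, and analytic embeddings $K_\sigma:\Sigma\to S$, $\sigma\in\mathcal C$, such that $K_0$ is the inclusion and:
\begin{enumerate}
\item[(K1)] the $K_\sigma$ extend holomorphically to a fixed complex neighbourhood of $\Sigma$, where they are Lipschitz in $\sigma$ for the sup norm;
\item[(K2)] the geodesic flow preserves $\Sigma_\sigma:=K_\sigma(\Sigma)$, and also the push-forward by $K_\sigma$ of a fixed analytic area form $\mathrm dA$ on $\Sigma$;
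\item[(K3)] for $\sigma<\sigma'$, $\Sigma_{\sigma'}$ lies on the positive side of $\Sigma_\sigma$, at distance at least $c(\sigma'-\sigma)$.
\end{enumerate}
\end{defn}

\begin{defn}
A closed geodesic $\gamma$ is a \emph{twist geodesic} if its Poincar\'e map has eigenvalues $e^{\pm i\alpha}$, with $\alpha$ real and $e^{ik\alpha}\ne1$ for $1\le k\le4$, and has non-zero first Birkhoff coefficient. We write $\gamma^\pm\subset S$ for its two oriented lifts.
\end{defn}

\begin{rem}\label{rem:kam}
We use the KAM theorem in the following form (\cite[Theorem A]{po2}, \cite{po1}; see also \cite{laz}). A small analytic perturbation of a non-degenerate integrable Hamiltonian has a family of invariant tori, indexed by a set of positive measure of frequencies with $|\omega\cdot k|\ge c|k|^{-\nu}$ for $k\in\mathbb Z^2\setminus\{0\}$. Their parametrizations linearize the flow, are holomorphic on a common strip, and are Lipschitz in $\omega$ there. The tori are the images of unperturbed ones under a diffeomorphism.

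Project the tori radially to $S$, restrict to a line of frequencies, and place $\sigma=0$ at a density point. This gives (K1)--(K3). Thus KAM barriers, made of two nearby tori, exist for all small analytic perturbations of a non-degenerate integrable metric. After a Birkhoff normalization, the theorem also applies near a twist geodesic. Hence there are KAM barriers for which $S_-$ is an arbitrarily small neighbourhood of $\gamma^+\cup\gamma^-$.
\end{rem}

Fix an analytic embedding $x:M\to\mathbb R^D$ \cite{gra}. For $\zeta=(m,\xi)\in S$, let $\tilde\xi\in\mathbb R^D$ be the vector tangent to $x(M)$ at $x(m)$ with $\tilde\xi\cdot\mathrm d_mx=\xi$. The Gaussian wave packet at $\zeta$ is
$$
e_{\zeta,\lambda}:=\lambda^{1/2}\exp\Big(i\lambda\,\tilde\xi\cdot\big(x-x(m)\big)-\frac\lambda2\,|x-x(m)|^2\Big).
$$
Its $L^2$ norm is bounded above and below.

\begin{thm}\label{thm:1}
Let $\Sigma$ be a KAM barrier, $\mathcal K_\pm\subset S_\pm$ compact sets, and $\epsilon>0$. There is $c>0$ such that, for $\lambda\gg0$ and $\zeta_\pm\in\mathcal K_\pm$,
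$$
\Big|\big\langle e^{it\sqrt\Delta}\,e_{\zeta_-,\lambda},\,e_{\zeta_+,\lambda}\big\rangle\Big|\le e^{-c\lambda}
\qquad\text{for all }|t|\le\lambda^{2-\epsilon}.
$$
\end{thm}

For bounded $t$ this is propagation of analytic singularities. The point is that $c$ does not deteriorate with $t$, even far beyond the Heisenberg time, which is of order $\lambda$.

\subsection{Concentration of eigenfunctions}

Let $\gamma$ be a twist geodesic. Its trace is locally a finite union of analytic arcs, so it is the zero set of an analytic function $\psi\ge0$ on $M$ \cite{car}. Passing to a power, we assume that $\psi$ vanishes to order at least six. Then $\gamma$ is a twist geodesic for each of the metrics
$$
g_t:=e^{-2t\psi}g\qquad(t\in\mathbb R).
$$

\begin{thm}\label{thm:2}
For almost every $t$, every orthonormal eigenbasis of $(M,g_t)$ has the following property. For each neighbourhood $U$ of $\gamma$ there are $c>0$ and a set $\mathcal J\subset\mathbb N$ of positive lower density such that
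$$
\|\varphi_j\|_{L^2(M\setminus U)}\le e^{-c\lambda_j}\qquad(j\in\mathcal J).
$$
\end{thm}

Having a twist geodesic is a $\mathcal C^\infty$-open condition. It holds for some analytic metric on every closed surface: insert a suitable band of revolution and approximate. The metrics given by Theorem \ref{thm:2} are dense in this open set. We do not know whether the exceptional values of $t$ can be dispensed with.

\subsection{Applications}

Donnelly and Fefferman \cite{df} proved that $\|\varphi_j\|_{L^2(V)}\ge e^{-C\lambda_j}$ for each non-empty open $V$ and $j\gg0$. For the metrics of Theorem \ref{thm:2}, a positive proportion of the eigenfunctions attain this rate. In the complex domain we obtain the following.

\begin{cor}\label{cor:tube}
Let $t$ be as in Theorem \ref{thm:2}, let $\tau\in(0,\tau_1)$, and let $\mathcal U$ be a neighbourhood of $\gamma^+\cup\gamma^-$ in the tube boundary $X^\tau$ of $g_t$. There are $c>0$ and a set $\mathcal J$ of positive lower density such that:
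\begin{enumerate}
\item $e^{-2\tau\lambda_j}|\tilde\varphi_j|^2\le e^{-c\lambda_j}$ on $X^\tau\setminus\mathcal U$, for $j\in\mathcal J$;
\item (\ref{eq:zeros}) fails along every subsequence of $\mathcal J$, and therefore along every sequence of density one.
\end{enumerate}
\end{cor}

The proofs do not use a normal form valid on the whole Cantor family. Each torus receives its own analytic action operator. With $h=1/\lambda$, crossing a layer of width $\delta$ slightly larger than $h$ around one torus costs a factor $e^{-c\delta/h}$. The action operators depend monotonically on the torus, so these factors can be multiplied, and positive measure provides about $1/\delta$ of them.

Some of the tools have well known models. Exponential weights in phase space are treated in \cite{mar}, and the norms of \S\ref{sec:alg} are a non-commutative version of those in \cite{bgp}. Chaining resolvent bounds across barriers goes back to \cite{fs}. The maximum principle is used as in \cite{tz}, and the averaging in $t$ is inspired by \cite{has,gh}.

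\section{Preliminaries}

Throughout, $h>0$ is small, and $c,C$ are positive constants independent of $h$ and $\sigma$. Set
$$
P:=h^2\Delta,\qquad\Lambda:=(1+P)^{-1},\qquad H:=1-2\Lambda,\qquad q:=\frac{|\xi|^2-1}{|\xi|^2+1}.
$$
Then $H$ is bounded and has symbol $q$. Moreover $S=\{q=0\}$, and $\{q,\cdot\}$ generates the geodesic flow on $S$. Let $\mathcal P$ be the analytic sphere bundle obtained by adding a point to each fibre of $T^*M$. Both $q$ and the vector field $\{q,\cdot\}$ are analytic on $\mathcal P$.

A family of analytic functions on a compact manifold is called \emph{bounded}, or \emph{Lipschitz}, if it is so for the sup norm on a fixed complex neighbourhood.

\subsection{The smooth calculus}

Identify functions with half-densities. We say that a semiclassical pseudodifferential operator of order zero has \emph{pure symbol} $a$ if its Weyl symbol in each chart is $a+O(h^2)$. Besides G\aa rding's inequality, we use the following standard facts \cite{ds,zw}, which are uniform on bounded families.
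\begin{enumerate}
\item[(S1)] If $A,B$ have pure symbols $a,b$, then $\frac ih[A,B]$ and $ABA$ have pure symbols $\{a,b\}$ and $a^2b$. An operator with pure symbol $0$ has norm $O(h^2)$.
\item[(S2)] If $Y$ is self-adjoint with pure symbol $y$, then $e^{itY}$ has pure symbol $e^{ity}$, with bounds that are polynomial in $t$.
\end{enumerate}

\subsection{An algebra of analytic operators}\label{sec:alg}

Let $V_i:=\nabla x_i$ and $D_i:=\frac hi\big(V_i+\frac12\mathrm{div}\,V_i\big)$. A \emph{differential operator of order $\le k$} will mean a finite sum of terms $h^nfD_{i_1}\cdots D_{i_l}$, with $n\ge0$, $l\le k$, and $f$ analytic. Since the $V_i$ span $TM$, $P$ is such an operator. A commutator of operators of orders $k$ and $k'$ is $h$ times an operator of order $\le k+k'-1$. Put
$$
\mathcal L:=\{\Lambda E\Lambda:\ E\text{ a differential operator of order}\le4\}.
$$
This space contains $x_i$, $\Lambda$ and $\Lambda D_i$, and is closed under adjoints.

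Let $Y_1,\dots,Y_N\in\mathcal L$ be the Hermitian real and imaginary parts of
$$
x_i,\qquad\Lambda,\qquad\Lambda D_i,\qquad\Lambda D_{i_1}\cdots D_{i_l}\Lambda\quad(0\le l\le4),
$$
multiplied by constants so that $\|Y_a\|\le1$. A \emph{letter} is either one of the $Y_a$, with length $1$, or a unitary $e^{ik\cdot Y}$, $k\in\mathbb R^N$, with length $\sum|k_a|$. A \emph{word} $w$ is a finite product of letters, and its length $\ell(w)$ is the sum of theirs. For $r>0$ define
$$
\|B\|_r:=\inf\Big\{\int e^{r\ell(w)}\,\mathrm d|\mu|(w)\ :\ B=\int w\,\mathrm d\mu(w)\Big\},
$$
where $\mu$ ranges over complex measures on words. This norm is submultiplicative, is invariant under adjoints, and dominates the operator norm. An $h$-dependent operator is \emph{admissible} if $\|B\|_r=O(1)$ for some $r>0$.

\begin{lem}\label{lem:gen}
The elements of $\mathcal L$, and the operators $h^{-1}[Y_a,Y_b]$, are admissible.
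\end{lem}

We first record a consequence of Cartan's Theorem B and the open mapping theorem.
\begin{enumerate}
\item[(E)] Let $Z\subset\mathbb R^n$ be a compact analytic submanifold. Bounded holomorphic functions on a given complex neighbourhood of $Z$ extend to bounded holomorphic functions on a strip around $\mathbb R^n$, periodic for a large lattice. The extension can be chosen linear, bounded and compatible with conjugation: take the one of least $L^2$ norm, and shrink the strip.
\end{enumerate}

\begin{proof}
By (E), an analytic function $f$ on $M$ is a Fourier series in $x$ with exponentially decaying coefficients, so it is admissible. We have $[f,P]=h(\sum D_if_i+hf_0)$ with analytic $f_i$. Hence $\Lambda f\Lambda^{-1}=f+\Lambda[f,P]$ is admissible. So is
$$
\Lambda fD_{i_1}\cdots D_{i_l}\Lambda=(\Lambda f\Lambda^{-1})(\Lambda D_{i_1}\cdots D_{i_l}\Lambda),
$$
which proves the first claim.

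Let $G:=\Lambda^2$ and $T:=(1+P)^2$, so that $\Lambda E\Lambda=\Lambda(EG)\Lambda^{-1}$. Let $\mathcal R$ be the algebra generated by the $EG$ with $E$ of order $\le4$. It suffices to show that $h^{-1}[EG,FG]\in\mathcal R$ for $E,F$ of order $\le4$. Now
$$
[EG,FG]=[E,F]G^2-EG\,[T,F]G^2+FG\,[T,E]G^2 .
$$
So we only need $E'G^2\in\mathcal R$ for $E'$ of order $k\le7$. This is clear for $k\le4$. Otherwise $E'$ is a sum of products $E_1E_2$, of orders $\le4$ and $\le k-4$, and
$$
E_1E_2G^2=E_1G\,\big(E_2G+[T,E_2]G^2\big).
$$
As $[T,E_2]$ has order $\le k-1$, we conclude by induction.
\end{proof}

\begin{lem}\label{lem:conj}
Let $r$ be small, and let $A$ be self-adjoint with $\|A\|_r\le C$. Write $B^{(s)}:=e^{sA/h}Be^{-sA/h}$. Then $\|[A,B]\|_{r/2}\le Ch\|B\|_r$. Moreover, there is $s_0>0$ such that for real $|s|\le s_0$
\begin{align}
\|B^{(s)}-B\|_{r/4}&\le C|s|\,\|B\|_r,\label{eq:conj}\\
\|B^{(s)}\|&\le C\,\|B\|^{1-|s|/s_0}\,\|B\|_r^{|s|/s_0}.\label{eq:three}
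\end{align}
\end{lem}

\begin{proof}
Expand the commutator of two words by the Leibniz rule and the identity
$$
[e^{iX},B]=i\int_0^1e^{iuX}[X,B]\,e^{i(1-u)X}\,\mathrm du .
$$
The result is a superposition of products $w_1[Y_a,Y_b]w_2$, of total mass at most $\ell(w)\ell(w')$, with $\ell(w_1)+\ell(w_2)\le\ell(w)+\ell(w')$. By Lemma \ref{lem:gen}, for $r'<r''\le r$,
$$
\|[A,B]\|_{r'}\le\frac{Ch\,\|A\|_r\,\|B\|_{r''}}{(r-r')(r''-r')} .
$$
This gives the first claim. Descending from $r/2$ to $r/4$ in $k$ equal steps, we get $\|\mathrm{ad}_A^kB\|_{r/4}\le(Chk)^k\|B\|_r$. So the series $B^{(s)}=\sum_k(s/h)^k\,\mathrm{ad}_A^kB/k!$ converges for small $s$, and (\ref{eq:conj}) follows.

For imaginary $s$ the conjugation is unitary. Hence the entire function $s\mapsto B^{(s)}$ has norm $\|B\|$ on $\Re s=0$, and norm at most $C\|B\|_r$ on $|\Re s|\le s_0$. The three lines theorem gives (\ref{eq:three}).
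\end{proof}

\begin{lem}\label{lem:prod}
\begin{enumerate}
\item Let $A_1,A_2,A_3$ be self-adjoint and admissible, with $A_1+A_2+A_3\le-2c$. For all small $s>0$,
$$\big\|e^{sA_1/h}e^{sA_2/h}e^{sA_3/h}\big\|\le e^{-cs/h}.$$
\item Let $A,A'$ be self-adjoint, with $\|A\|_r\le C$, $\|A'-A\|_r\le Cd$ and $A'-A\le-2cd$ for some $d>0$. For all $s>0$ below a threshold independent of $d$,
$$\big\|e^{sA'/h}e^{-sA/h}\big\|\le e^{-cds/h}.$$
\end{enumerate}
\end{lem}

\begin{proof}
Call the product $X(s)$, and write $h\dot X=XZ$. By (\ref{eq:conj}), $Z=A_1+A_2+A_3+O(s)$ in the first case, and $Z=(A'-A)^{(s)}=A'-A+O(sd)$ in the second. Now integrate $h\frac{\mathrm d}{\mathrm ds}(XX^*)=X(Z+Z^*)X^*$.
\end{proof}

The generators proportional to $x_i$, $\Lambda$ and $\Lambda D_i+D_i\Lambda$ have pure symbols, and these symbols embed $\mathcal P$ analytically in a Euclidean space. Call this subfamily $Y'$. For $f$ analytic on $\mathcal P$, let $\sum F_ke^{ik\cdot y}$ be its extension (E), and set
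$$
Q(f):=\sum_kF_k\,e^{ik\cdot Y'} .
$$
On functions holomorphic in a given complex neighbourhood, $Q$ is linear and $\|Q(f)\|_r\le C\sup|f|$ for some $r>0$. By (S2), $Q(f)$ has pure symbol $f$. It is self-adjoint when $f$ is real.

\begin{lem}\label{lem:packet}
Let $A$ be a self-adjoint admissible pseudodifferential operator of order zero, with principal symbol $a$. Suppose that $\kappa:=h\lambda\in[1/2,2]$, that $\zeta=(m,\xi)\in S$, and that $a(m,\kappa\xi)\le-c$. Then $\|\one(A\ge0)\,e_{\zeta,\lambda}\|\le e^{-c'/h}$.
\end{lem}

\begin{proof}
Let $d:=|x-x(m)|^2$ and $e':=e^{ud/h}e_{\zeta,\lambda}$, with $0\le u\le1/8$. Then $\|e'\|\le C$, and $e'=\lambda^{1/2}e^{i\phi/h}$ with $\phi$ analytic and $\mathrm d_m\phi=\kappa\xi$. The operators $L_i:=\frac hiV_i-V_i\phi$ annihilate $e'$. So does
$$
B:=\sum_i(\Lambda L_i)^*\Lambda L_i+\sum_{i,j}(\Lambda L_iL_j)^*\Lambda L_iL_j ,
$$
which is admissible by Lemma \ref{lem:gen}. Let $b\ge0$ be its principal symbol. The function $d+b$ vanishes only at $(m,\kappa\xi)$, and is bounded away from zero at fibre infinity. Hence $a-K(d+b)\le-c/2$ for a large $K$ independent of $u$. Take $s$ small and $u=sK$. Then
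$$
\|\one(A\ge0)e_{\zeta,\lambda}\|\le\|e^{sA/h}e_{\zeta,\lambda}\|=\|e^{sA/h}e^{-sKd/h}e^{-sKB/h}e'\| ,
$$
and G\aa rding's inequality and Lemma \ref{lem:prod} apply.
\end{proof}

\subsection{Action functions}

Let $\Sigma$ be a KAM barrier. We may replace $\mathcal C$ by $\mathcal C\cap[0,a]$ for any $a>0$. We write $\sigma_*:=\max\mathcal C$.

\begin{prop}\label{prop:action}
Let $U\subseteq M$ be an open set containing the projection of $\overline{S_-}$. If $\sigma_*$ is small, there is a Lipschitz family $(I_\sigma)_{\sigma\in\mathcal C}$ of real-valued analytic functions on $\mathcal P$ such that:
\begin{enumerate}
\item $I_\sigma|_S$ vanishes exactly on $\Sigma_\sigma$, transversally, and $\pm I_0>0$ on $S_\pm$;
\item $\{q,I_\sigma\}=I_\sigma^2\,b_\sigma+q^2\,b'_\sigma$, with bounded families $b_\sigma$, $b_\sigma'$;
\item $I_\sigma-I_{\sigma'}\ge c\,(\sigma'-\sigma)$ on all of $\mathcal P$, for $\sigma<\sigma'$;
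\item $I_\sigma>0$ at all points of $\mathcal P$ lying over $M\setminus U$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{A local function.} Fix an analytic vector field near $\Sigma$, transverse to $\Sigma$ and pointing into $S_+$. Flowing from $K_\sigma(\theta)$ for time $n$ gives coordinates $(\theta,n)$ near $\Sigma$. Write the Liouville form of $S$ as $\varrho_\sigma(\theta,n)\,\mathrm dn\wedge\mathrm dA$ with $\varrho_\sigma>0$, and put $j_\sigma:=\varrho_\sigma(\theta,0)\,n$. By (K1), this is a Lipschitz family on a fixed complex neighbourhood of $\Sigma$.

The Liouville form is $(1+O(j_\sigma))\,\mathrm dj_\sigma\wedge\mathrm dA$. By (K2), the divergence of the geodesic field along $\Sigma_\sigma$ is therefore $\partial\{q,j_\sigma\}/\partial j_\sigma$. This divergence vanishes, so
\begin{equation}\label{eq:j2}
\{q,j_\sigma\}=O(j_\sigma^2).
\end{equation}

\emph{A global function on $S$.} Let $\Omega$ be a thin Stein neighbourhood of $S$ in its complexification. Let $\chi,\chi_1$ be cut-offs equal to $1$ near $\Sigma$, with $\chi$ supported in the domain of $j_\sigma$ and $\chi=1$ near $\mathrm{supp}\,\chi_1$. Choose all of these invariant under conjugation. Let $\varsigma=\pm1$ near $S_\pm$. For $\Omega$ thin and $\sigma_*$ small, $\Re(\varsigma j_\sigma)\ge c$ on $\mathrm{supp}\,\chi\setminus\{\chi_1=1\}$.

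Let $\tilde J$ be $j_\sigma$ where $\chi=1$, and $\varsigma\exp(\chi\log(\varsigma j_\sigma))$ elsewhere. Solve in turn
$$
\bar\partial u=\log(\varsigma j_\sigma)\,\bar\partial\chi,\qquad
\bar\partial v=\frac{u\,\bar\partial\chi_1}{\tilde Je^{-u}} ,
$$
taking the solutions of least $L^2$ norm and shrinking $\Omega$ each time. Then $\tilde Je^{-u}$ and $\chi_1u-\tilde Je^{-u}v$ are holomorphic, and so is
$$
J_\sigma:=\tilde Je^{-u}\exp\big(\chi_1u-\tilde Je^{-u}v\big).
$$
The solution operators are linear and independent of $\sigma$, so interior estimates show that $J_\sigma$ is a Lipschitz family. It is real on $S$ and vanishes there only on $\Sigma_\sigma$. Near $\Sigma$ it equals $j_\sigma+O(j_\sigma^2)$, so it satisfies (\ref{eq:j2}).

\emph{Extension to $\mathcal P$.} The field $\xi\cdot\partial_\xi$ is analytic on $\mathcal P$, and $\xi\cdot\partial_\xi\,q=1$ on $S$. Using (E) twice, we can extend analytic functions from $S$ to $\mathcal P$, boundedly and linearly, with a prescribed radial derivative along $S$. Extend $J_\sigma$ with zero radial derivative, and set
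$$
I_\sigma:=J_\sigma+R_0\,q^2-R\,\sigma\,(J_\sigma^2+q^2).
$$
Choose $R_0$ so that $J_0+R_0q^2>0$ over $M\setminus U$. For any $R$, statements 1 and 4 then hold if $\sigma_*$ is small.

Let $d:=\sigma'-\sigma>0$. By (K3), $J_\sigma-J_{\sigma'}\ge cd$ on $\Sigma_\sigma$. This difference is $O(d)$ in $\mathcal C^1$, so the inequality persists, with a smaller $c$, on a fixed neighbourhood of $\Sigma$ in $\mathcal P$. Outside that neighbourhood $J_{\sigma'}^2+q^2\ge c$. Since
$$
I_\sigma-I_{\sigma'}=(J_\sigma-J_{\sigma'})+Rd\,(J_{\sigma'}^2+q^2)+O(R\sigma_*d),
$$
statement 3 follows on taking $R$ large and then $\sigma_*$ small.

Finally, near $S$ the function $I_\sigma$ differs by $O(q^2)$ from a function homogeneous of degree zero. By (\ref{eq:j2}) and homogeneity, $\{q,I_\sigma\}=I_\sigma^2\,b^\flat_\sigma+O(q^2)$ with $b_\sigma^\flat$ analytic near $S$. Let $b_\sigma$ be a global function with the same $1$-jet along $S$, and let $b_\sigma':=(\{q,I_\sigma\}-I_\sigma^2b_\sigma)/q^2$. All the divisions are by functions vanishing with uniform transversality, so the families are bounded.
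\end{proof}

\section{Proof of Theorem \ref{thm:1}}

\subsection{Preamble}

Set
$$
A_\sigma:=Q(I_\sigma),\qquad\Pi_-:=\one(A_0<0),\qquad\Pi_+:=\one(A_{\sigma_*}>0).
$$
By statement 3 of Proposition \ref{prop:action} and G\aa rding's inequality, applied to $(I_\sigma-I_{\sigma'})/(\sigma'-\sigma)$, the second part of Lemma \ref{lem:prod} applies. It gives $c_1>0$ such that, for all small $\beta>0$,
\begin{equation}\label{eq:nest}
\big\|e^{\beta A_{\sigma'}/h}e^{-\beta A_\sigma/h}\big\|\le e^{-c_1\beta(\sigma'-\sigma)/h}\qquad(\sigma<\sigma').
\end{equation}
In particular $\|\Pi_+\Pi_-\|\le e^{-c/h}$.

By statement 4, there is an analytic $f$ on $M$ with $f\ge0$ on $M\setminus U$ and $f<I_{\sigma_*}$ on $\mathcal P$. So the first part of Lemma \ref{lem:prod} gives
\begin{equation}\label{eq:space}
\|\one_{M\setminus U}\,(1-\Pi_+)\|\le\|e^{sf/h}e^{-sA_{\sigma_*}/h}\|\le e^{-c/h}.
\end{equation}

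Both theorems rest on the next estimate.

\begin{prop}\label{prop:main}
Let $\epsilon\in(0,1)$ and $\eta:=h^{2-\epsilon}$. There is $c>0$ such that
$$
\big\|\Pi_+(H-z)^{-1}\Pi_-\big\|\le e^{-c/h}\qquad\text{whenever}\quad2|\Im z|\ge\max(\eta,|z|).
$$
\end{prop}

Fix a small $\beta>0$, and put
$$
\delta:=h^{1-\epsilon/4},\qquad W(a):=\big(1+e^{-2\beta a/h}\big)^{-1/2}.
$$
Thus $W(a)\le\min(1,e^{\beta a/h})\le\sqrt2\,W(a)$. The quantity $\|W(A_\sigma)u\|$ measures the part of $u$ lying beyond $\Sigma_\sigma$. We first cross a single torus.

\begin{lem}\label{lem:one}
If $\beta$ is small, $z$ is as in Proposition \ref{prop:main}, and $(H-z)u=f$, then for all $\sigma\in\mathcal C$
$$
\|W(A_\sigma)u\|\le Ch^{-3}\Big(\|W(A_\sigma)f\|+e^{-\beta\delta/h}\,\|W(A_\sigma+\delta)u\|\Big).
$$
\end{lem}

\begin{proof}
Write $A=A_\sigma$, $B=Q(b_\sigma)$ and $B'=Q(b'_\sigma)$. By (S1) and Proposition \ref{prop:action},
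$$
\tfrac ih[H,A]=ABA+HB'H+E,\qquad\|E\|\le Ch^2 .
$$
The operator $E$ is admissible because the other terms are. By (\ref{eq:three}), $\|E^{(s)}\|\le C\delta^2$ for $|s|\le\beta$, provided $\beta\le\epsilon s_0/4$. Also $(ABA)^{(s)}=B^{(s)}A^2+[A,B]^{(s)}A$, and $h\|Av\|\le\|A^2v\|+h^2\|v\|$. So for every $v$
$$
\Big\|\frac{\mathrm d}{\mathrm ds}H^{(s)}v\Big\|\le C\big(\|H^{(s)}v\|+\|A^2v\|+\delta^2\|v\|\big).
$$
By Gronwall's lemma, with $C$ independent of $\beta$,
\begin{equation}\label{eq:gron}
\|(H^{(\pm\beta)}-H)v\|\le C\beta\,\big(\|Hv\|+\|A^2v\|+\delta^2\|v\|\big).
\end{equation}

Let $F:=W(A)^2$, $\Gamma:=\big(2\cosh(\beta A/h)\big)^{-1}$ and $v:=\Gamma u$. Substitute $u=(e^{\beta A/h}+e^{-\beta A/h})v$ in the equation and apply $\Gamma$. This gives the exact identity
$$
(H-z)v=\Gamma f-F\,(H^{(-\beta)}-H)v-(1-F)(H^{(\beta)}-H)v .
$$
We have $\|(H-z)v\|\ge|\Im z|\,\|v\|$, and hence $\|Hv\|\le3\|(H-z)v\|$. For small $\beta$, (\ref{eq:gron}) therefore yields
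$$
\eta\|v\|\le C\big(\|\Gamma f\|+\|A^2v\|+\delta^2\|v\|\big).
$$
Now $\|A^2v\|\le\delta^2\|v\|+C\|\one(|A|>\delta)\,v\|$ and $\delta^2=o(\eta)$. As functions of $A$, we have $\Gamma\le W(A)$ and
$$
\one(|A|>\delta)\,\Gamma\le\sqrt2\,e^{-\beta\delta/h}\,W(A+\delta).
$$
Consequently
\begin{equation}\label{eq:layer}
\|\Gamma u\|\le C\eta^{-1}\big(\|W(A)f\|+e^{-\beta\delta/h}\|W(A+\delta)u\|\big).
\end{equation}

This bounds $u$ on the torus. To bound it beyond the torus, we compute the flux. Since $F=(1+e^{-2\beta A/h})^{-1}$,
$$
[F,H]=\Gamma\,\big(H^{(\beta)}-H^{(-\beta)}\big)\,\Gamma .
$$
The imaginary part of $\langle(H-z)u,Fu\rangle=\langle f,Fu\rangle$ thus gives
$$
|\Im z|\,\|W(A)u\|^2\le\|W(A)f\|\,\|W(A)u\|+C\|\Gamma u\|^2 .
$$
Together with (\ref{eq:layer}) and $\eta^{-3/2}\le h^{-3}$, this proves the Lemma.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
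A greedy choice gives points $0=\sigma_0<\dots<\sigma_n=\sigma_*$ of $\mathcal C$ with
$$
\sigma_j-\sigma_{j-1}\ge\delta/c_1,\qquad n\ge c_1|\mathcal C|/\delta-1 .
$$
Let $f=\Pi_-f$ be a unit vector, $u:=(H-z)^{-1}f$, and $m_j:=\|W(A_{\sigma_j})u\|$. By (\ref{eq:nest}),
$$
\|W(A_{\sigma_j})f\|\le\|e^{\beta A_{\sigma_j}/h}f\|\le e^{-j\beta\delta/h}.
$$
Split $u=u'+u''$, with $u'':=\one(A_{\sigma_{j-1}}<0)\,u$. Again by (\ref{eq:nest}),
\begin{align*}
\|W(A_{\sigma_j}+\delta)u\|&\le\|u'\|+\|e^{\beta(A_{\sigma_j}+\delta)/h}u''\|\\
&\le\|u'\|+\|e^{\beta A_{\sigma_{j-1}}/h}u''\|\le2\,m_{j-1}.
\end{align*}
Let $\vartheta:=e^{-\beta\delta/(2h)}$, which is $O(h^\infty)$. Lemma \ref{lem:one} gives
$$
m_j\le Ch^{-3}\big(\vartheta^{2j}+\vartheta^2m_{j-1}\big).
$$
Since $m_0\le2/\eta$, induction yields $m_j\le2\vartheta^j/\eta$. Therefore
$$
\|\Pi_+u\|\le\sqrt2\,m_n\le e^{-c_1\beta|\mathcal C|/(3h)}.\qedhere
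$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We may assume $\epsilon<1$. Take $U=M$, and $\sigma_*$ so small that $I_{\sigma_*}>0$ on $\mathcal K_+$. Write $e_\pm:=e_{\zeta_\pm,\lambda}$, and fix a small $a>0$. Let
$$
k=\lambda'\pm i\lambda^{-1+\epsilon/2},\qquad|\lambda'/\lambda-1|\le3a,\qquad h=1/\lambda' .
$$
By Lemma \ref{lem:packet}, $\|(1-\Pi_\pm)e_\pm\|\le e^{-c\lambda}$. For $y:=h^2k^2$ and $z:=(y-1)/(y+1)$ we have
$$
(H-z)^{-1}=\tfrac12(y+1)\big(1+(y+1)(P-y)^{-1}\big).
$$
Proposition \ref{prop:main} applies to this $z$, with $\epsilon/2$ in place of $\epsilon$. As $\Pi_+\Pi_-$ is also exponentially small,
\begin{equation}\label{eq:res}
|\langle(\Delta-k^2)^{-1}e_-,e_+\rangle|\le e^{-c\lambda}.
\end{equation}

Let $e_-'$ be the spectral component of $e_-$ in $|\sqrt\Delta/\lambda-1|\le a$. Lemma \ref{lem:packet}, with $h=1/\lambda$ and $A=H^2-a^2/4$, shows that $\|e_--e_-'\|\le e^{-c\lambda}$. So $\mathcal G(k):=\langle(\Delta-k^2)^{-1}e'_-,e_+\rangle$ also satisfies (\ref{eq:res}).

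Between the two horizontal lines, $\mathcal G$ is holomorphic and bounded where $3a/2\le|\Re k/\lambda-1|\le3a$. By the two constants theorem in these long thin rectangles, $\mathcal G$ is exponentially small on the segments $\Re k=(1\pm2a)\lambda$ as well. Integrate $2k\,e^{itk}\mathcal G(k)$ around the rectangle bounded by these segments and the two lines. For $|t|\le\lambda^{2-\epsilon}$ we have $|e^{itk}|\le e^{\lambda^{1-\epsilon/2}}$ on the contour, and the Theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}

We shall use Weyl's law, and H\"ormander's bound \cite{hor}: an interval $[\lambda,\lambda+1]$, $\lambda\ge1$, contains at most $C\lambda$ of the $\lambda_j$.

Cut the sequence $(\lambda_j)_{j\ge2}$ wherever $\lambda_{j+1}-\lambda_j\ge\lambda_j^{-14}$, and call the pieces \emph{clusters}. A cluster near $\lambda$ has diameter $O(\lambda^{-13})$. Call $j$ \emph{crowded} if more than $\lambda_j/\log^2\lambda_j$ frequencies, counted with multiplicity, lie within $\lambda_j^{-1/4}$ of $\lambda_j$.

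\subsection{Spectral projectors}

\begin{lem}\label{lem:proj}
Let $\Pi_\pm$ be the projectors of a KAM barrier. Suppose that $j$ is large and not crowded. Let $h=1/\lambda_j$, and let $\Pi$ be the spectral projector of the cluster of $\lambda_j$. Then $\|\Pi_+\Pi\,\Pi_-\|\le e^{-c/h}$.
\end{lem}

\begin{proof}
Take $\eta=h^{3/2}$. Let $z_1,\dots,z_n$ be the eigenvalues of $H$ in $|z|<2\eta$; then $n\le h^{-1}/\log^2(1/h)$. Put $p(z):=\prod_i(z-z_i)/\eta$. The function $p(z)\,\Pi_+(H-z)^{-1}\Pi_-$ is holomorphic for $|z|<2\eta$.

On $|z|=\eta$ its norm is at most $3^n/\eta$. On the arcs where $|\Im z|\ge\eta/2$ it is at most $3^ne^{-c/h}$, by Proposition \ref{prop:main}. By the two constants theorem it is at most $e^{-c'/h}$ on $|z|\le\eta/2$.

In this disc, surround the cluster by a circle at distance at least $h^{16}$ from the spectrum of $H$. There $|p|\ge h^{16n}=e^{-o(1/h)}$. Integrating the resolvent over the circle proves the claim.
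\end{proof}

\subsection{Uncrowded eigenfunctions inside a barrier}

\begin{lem}\label{lem:count}
Let $\Sigma$ be a barrier around a twist geodesic, as in Remark \ref{rem:kam}. There are $c>0$ and a set of uncrowded indices $j$, of positive lower density, such that $\|\Pi_-\varphi_j\|\ge c$ for $h=1/\lambda_j$.
\end{lem}

\begin{proof}
Choose a second such barrier $\Sigma'$ inside $S_-$, with action functions $I'_\sigma$. Fix $\chi_0\in\mathcal C_c^\infty(T^*M;[0,1])$, supported in $\{I_0<0\}$ and equal to $1$ near all the $\Sigma'_\sigma$. Since $\Op(\chi_0)(1-\Pi_-)=O(h)$, it suffices to bound $\|\Op(\chi_0)\varphi_j\|$ from below. Changing $h$ by a factor $1+o(1)$ changes this norm by $o(1)$.

Fix $h$, and put $\varpi:=h^{1/10}$ and $L:=\log^3(1/h)$. The number of eigenvalues of $H$ in $[-2\varpi,2\varpi]$ is comparable to $\varpi h^{-2}$. We show that a fixed proportion of them have the required property.

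Let $\theta$ be angles linearizing the flow on $\Sigma'_\sigma$, extended smoothly to a neighbourhood, so that $\{q,\theta\}=\omega$ on $\Sigma'_\sigma$. By time reversal, we can take the same $\omega$ on both components. With a bump function $0\le\chi\le1$ supported in $[-1,1]$, set
$$
a_\sigma:=\chi(I'_\sigma/\varpi)\,\chi(q/\varpi),\qquad U_k:=\Op(a_\sigma e^{ik\cdot\theta})\quad(k\in\mathbb Z^2,\ |k|\le L).
$$
Each derivative of these symbols costs $O(\varpi^{-1})$, so the usual calculus applies. By Proposition \ref{prop:action}, $\{q,a_\sigma\}=O(\varpi)$. Hence
\begin{equation}\label{eq:raise}
[H,U_k]=h\,(\omega\cdot k)\,U_k+O(h\varpi L).
\end{equation}
Moreover, $\|U_k\varphi_j\|^2$ and $\|U_k^*\varphi_j\|^2$ both equal $n_j+O(h^{1/2})$, where $n_j:=\|U_0\varphi_j\|^2$. The sum $\sum_jn_j=\|U_0\|_{\mathrm{HS}}^2$ is comparable to $\varpi^2h^{-2}$, and eigenvalues outside $[-2\varpi,2\varpi]$ contribute $O(h^\infty)$ to it.

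Divide $[-2\varpi,2\varpi]$ into intervals of length about $h^{5/4}$, and keep those intervals $Z$ that contain a crowded eigenvalue. By H\"ormander's bound, an interval of length $h$ meets at most $C\log^2(1/h)$ of them. Let $Z_k$ be the $hL^{-\nu-1}$-neighbourhood of $Z+h\,\omega\cdot k$. For fixed $Z$ these sets are disjoint, by the Diophantine condition.

If the eigenvalue of $\varphi_j$ lies in $Z$, then (\ref{eq:raise}) gives $\|\one(H\notin Z_k)\,U_k\varphi_j\|\le C\varpi L^{\nu+2}$. Writing $j\in Z$ for such indices, we deduce
$$
\sum_{j\in Z}\big(n_j-C\varpi^2L^{2\nu+4}\big)\le\|\one(H\in Z_k)\,U_k\|^2_{\mathrm{HS}}\le\sum_{j\in Z_k}\big(n_j+Ch^{1/2}\big).
$$
Average over the values of $k$, whose number is comparable to $L^2$, and sum over $Z$. Each eigenvalue lies in at most $CL\log^2(1/h)$ of the sets $Z_k$. So the crowded indices contribute at most
$$
C\,\frac{\log^2(1/h)}{L}\,\varpi^2h^{-2}+C\varpi^3L^{2\nu+4}h^{-2}=o(\varpi^2h^{-2})
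$$
to $\sum n_j$, and the uncrowded ones contribute at least $c\varpi^2h^{-2}$.

These bounds are uniform in $\sigma$. Since the parameter set has positive measure, we can choose $c/\varpi$ values of $\sigma$ for which the $a_\sigma$ have disjoint supports. Then $\sum a_\sigma^2\le\chi_0^2$. Adding up and using G\aa rding's inequality, the sum of $\|\Op(\chi_0)\varphi_j\|^2$ over the uncrowded indices in our range is at least $c\varpi h^{-2}$. The terms are bounded, so a fixed proportion of them are bounded below.
\end{proof}

\subsection{Clusters for almost every metric}

\begin{lem}\label{lem:pure}
For almost every $t$, every cluster of $g_t$ of sufficiently high frequency $\lambda$ has the following property: if $v,v'$ are unit vectors in its spectral subspace, then $|\langle\psi v,v\rangle-\langle\psi v',v'\rangle|\le1/\lambda$.
\end{lem}

\begin{proof}
Let $t$ range over a bounded interval. The Laplacian of $g_t$ is unitarily equivalent, by a multiplication operator, to $T_t:=e^{t\psi}\Delta_ge^{t\psi}$ on $L^2(M,g)$. The function $\Phi_J(t):=\sum_{j\le J}\lambda_j(t)^2$ is the minimum of the trace of the quadratic form of $T_t$ over subspaces $V$ of dimension $J$. Recall that $\lambda_J^2$ is comparable to $J$.

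If $V$ involves only frequencies $\le2\lambda_J(t)$ of $T_t$, Taylor's formula gives, for $|s|\le1$,
\begin{equation}\label{eq:fan}
\Phi_J(t+s)\le\mathrm{tr}_V\,T_t+s\,\mathrm{tr}_V(\psi T_t+T_t\psi)+CJ^2s^2 .
\end{equation}
Thus $\Phi_J-CJ^2t^2$ is concave, with Lipschitz constant $O(J^2)$. Take $s=J^{-3}$, and put $\mathcal D_J(t):=2\Phi_J(t)-\Phi_J(t+s)-\Phi_J(t-s)$. It follows that
$$
\int|\mathcal D_J(t)|\,\mathrm dt\le CJ^2s^2=CJ^{-4}.
$$

Suppose that the property fails at $t$ for a cluster with first index $J$, say $\langle\psi v',v'\rangle>\langle\psi v,v\rangle+1/\lambda$. Apply (\ref{eq:fan}) with $V$ spanned by the first $J-1$ eigenvectors and $v$. Apply it again with $v'$ and $-s$ in place of $v$ and $s$. On the cluster, $T_t=\lambda_J^2+O(J^{-6})$. Adding the two inequalities,
$$
\mathcal D_J(t)\ge c\,sJ^{1/2}-CJ^{-4}\ge c'J^{-5/2}.
$$
The set of such $t$ has measure $O(J^{-3/2})$, and the Borel--Cantelli lemma applies.
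\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Fix $t$ as in Lemma \ref{lem:pure}, and work with $g_t$. We may assume that $U$ is open. Choose a barrier around $\gamma^+\cup\gamma^-$ for which $\overline{S_-}$ projects into $U$. Let $\Pi_\pm$ be its projectors, so that (\ref{eq:space}) holds.

There is $\epsilon_0>0$ such that, for every unit vector $v$ in the spectral subspace of a high cluster, and $h^{-1}$ in that cluster,
\begin{equation}\label{eq:inside}
\langle\psi v,v\rangle\le\epsilon_0\quad\Longrightarrow\quad\|\Pi_-v\|\ge1/2 .
\end{equation}
Otherwise there is a sequence of such $v$ with $h\to0$, $\langle\psi v,v\rangle\to0$ and $\|\Pi_-v\|<1/2$. As $\|Hv\|=o(h)$, any defect measure of this sequence is an invariant probability measure on $S$. It is supported over the trace of $\gamma$, hence on $\gamma^+\cup\gamma^-$, where $I_0<0$. This forces $\|\Pi_-v\|\to1$, a contradiction.

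Choose a second barrier in the same way for the open set $U':=\{\psi<\epsilon_0/2\}$, with projectors $\Pi'_\pm$. Let $\mathcal J$ be the set that Lemma \ref{lem:count} provides for it. Take $j\in\mathcal J$ large and $h=1/\lambda_j$, and let $\Pi$ be the projector of the cluster of $\lambda_j$.

The vector $v:=\Pi\,\Pi'_-\varphi_j$ satisfies $\|v\|\ge\langle v,\varphi_j\rangle=\|\Pi_-'\varphi_j\|^2\ge c$. By Lemma \ref{lem:proj} and (\ref{eq:space}), it is exponentially small outside $U'$. Hence $\langle\psi v,v\rangle\le(\epsilon_0/2+o(1))\|v\|^2$.

By Lemma \ref{lem:pure}, the hypothesis of (\ref{eq:inside}) then holds for \emph{every} unit vector in the range of $\Pi$. So $\Pi\,\Pi_-\Pi\ge\Pi/4$, and $\varphi_j=\Pi\,\Pi_-u$ for some $u$ with $\|u\|\le4$. Lemma \ref{lem:proj}, applied to the first barrier, gives $\|\Pi_+\varphi_j\|\le4e^{-c/h}$. We conclude by (\ref{eq:space}), after removing finitely many indices from $\mathcal J$.
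\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{cor:tube}]
We may assume that $\mathcal U$ is open. By compactness, there is an open neighbourhood $U$ of $\gamma$, with $\overline U\ne M$, such that the geodesic of every point of $X^\tau\setminus\mathcal U$ leaves $\overline U$. Let $\mathcal J$ be given by Theorem \ref{thm:2}.

The functions $u_j:=\lambda_j^{-1}\log|\tilde\varphi_j|$ are plurisubharmonic, satisfy (\ref{eq:bdm}), and have $\max_Mu_j\to0$. So every sequence in $\mathcal J$ has a subsequence along which $u_j$ converges in $L^1_{\mathrm{loc}}(\tilde M^{\tau_1})$ to a plurisubharmonic $u\le\sqrt\rho$. By Hartogs' lemma, $\max_Mu=0$. Elliptic estimates make $\varphi_j$ uniformly exponentially small on compact subsets of $M\setminus\overline U$. By the two constants theorem, $u<0$ on a complex neighbourhood of $M\setminus\overline U$.

Consider the upper half of the complexification of a geodesic that leaves $\overline U$. There $\sqrt\rho$ is harmonic, so $u-\sqrt\rho$ is subharmonic or identically $-\infty$. It is non-positive and not identically zero, hence strictly negative. Thus $u<\tau$ on the compact set $X^\tau\setminus\mathcal U$. This holds for every limit $u$, so Hartogs' lemma gives
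$$
\limsup_{j\in\mathcal J}\ \max_{X^\tau\setminus\mathcal U}u_j<\tau .
$$
This is statement 1, once finitely many indices are removed.

Suppose that (\ref{eq:zeros}) holds along a subsequence of $\mathcal J$. By the Poincar\'e--Lelong formula, $u-\sqrt\rho$ is then pluriharmonic for some limit $u$. It is non-positive and vanishes at a point of $M$, so it vanishes identically. This contradicts $u<0$ on $M\setminus\overline U$.
\end{proof}

\section{Index of Notation}

\begin{enumerate}
\item $S$, $\varphi_j$, $\lambda_j$, $\sqrt\rho$, $X^\tau$, $e_{\zeta,\lambda}$, $\psi$, $g_t$: see the Introduction.
\item $\Sigma_\sigma$, $S_\pm$, $\mathcal C$: see Definition \ref{def:barrier}.
\item $P$, $\Lambda$, $H$, $q$, $\mathcal P$: see the beginning of \S2.
\item $\|\cdot\|_r$, $B^{(s)}$, $Q$: see \S\ref{sec:alg}.
\item $I_\sigma$: see Proposition \ref{prop:action}.
\item $A_\sigma$, $\Pi_\pm$, $\eta$, $\delta$, $\beta$, $W$: see \S3.1.
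\end{enumerate}

\begin{thebibliography}{99}

\bibitem{bgp} D. Bambusi, S. Graffi, T. Paul, \emph{Normal forms and quantization formulae}, Comm. Math. Phys. 207 (1999).

\bibitem{bdm} L. Boutet de Monvel, \emph{Convergence dans le domaine complexe des s\'eries de fonctions propres}, C. R. Acad. Sci. Paris 287 (1978).

\bibitem{bsu} O. Brodier, P. Schlagheck, D. Ullmo, \emph{Resonance-assisted tunneling}, Ann. Physics 300 (2002).

\bibitem{car} H. Cartan, \emph{Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes}, Bull. Soc. Math. France 85 (1957).

\bibitem{cr} R. Chang, A. Rabinowitz, \emph{Szeg\H{o} kernel asymptotics and concentration of Husimi distributions of eigenfunctions}, arXiv:2202.14013.

\bibitem{cdv} Y. Colin de Verdi\`ere, \emph{Quasi-modes sur les vari\'et\'es riemanniennes}, Invent. Math. 43 (1977).

\bibitem{dh} M. J. Davis, E. J. Heller, \emph{Quantum dynamical tunneling in bound states}, J. Chem. Phys. 75 (1981).

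\bibitem{ds} M. Dimassi, J. Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge University Press, 1999.

\bibitem{df} H. Donnelly, C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988).

\bibitem{djn} S. Dyatlov, L. Jin, S. Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022).

\bibitem{fs} J. Fr\"ohlich, T. Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. 88 (1983).

\bibitem{gp} S. Gallivanone, R. Paoletti, \emph{Equivariant scaling asymptotics for Poisson and Szeg\H{o} kernels on Grauert tube boundaries}, arXiv:2409.04753.

\bibitem{gh} S. Gomes, A. Hassell, \emph{Semiclassical scarring on tori in KAM Hamiltonian systems}, J. Eur. Math. Soc. 24 (2022).

\bibitem{gra} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958).

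\bibitem{has} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, Ann. of Math. 171 (2010).

\bibitem{hor} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).

\bibitem{laz} V. F. Lazutkin, \emph{KAM theory and semiclassical approximations to eigenfunctions}, Springer, 1993.

\bibitem{leb} G. Lebeau, \emph{A proof of a result of L. Boutet de Monvel}, in Algebraic and analytic microlocal analysis, Springer, 2018.

\bibitem{mar} A. Martinez, \emph{An introduction to semiclassical and microlocal analysis}, Springer, 2002.

\bibitem{pop} G. Popov, \emph{Invariant tori, effective stability, and quasimodes with exponentially small error terms, I and II}, Ann. Henri Poincar\'e 1 (2000).

\bibitem{po1} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982).

\bibitem{po2} J. P\"oschel, \emph{A lecture on the classical KAM theorem}, Proc. Sympos. Pure Math. 69 (2001).

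\bibitem{ral} J. V. Ralston, \emph{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. 51 (1976).

\bibitem{tz} S.-H. Tang, M. Zworski, \emph{From quasimodes to resonances}, Math. Res. Lett. 5 (1998).

\bibitem{z07} S. Zelditch, \emph{Complex zeros of real ergodic eigenfunctions}, Invent. Math. 167 (2007).

\bibitem{zw} M. Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
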